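\documentclass[11pt,a4paper]{article}
\usepackage{a4wide, amsmath, amssymb, amsthm}
\usepackage[shortlabels]{enumitem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\RS}{\widehat{\mathbb{C}}}
\newcommand{\Lift}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Ar}{Area}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\step}[1]{\medskip\noindent{\em #1}}

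\title{Rigidity and Self-Similarity of the Boundaries\\
of Rotation Domains of Bounded Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the fine structure of the boundary of a Siegel disk or Herman ring of bounded type, for a rational map of any degree, is determined by the rotation number and by the angles and multiplicities of the critical points on that boundary. When these data agree for two maps, the boundary conjugacy is $C^{1+\alpha}$-conformal everywhere, and the Julia sets are tightly similar at all corresponding boundary points. Nothing is assumed about the other critical orbits. This follows from a rigidity theorem for holomorphic maps near an invariant quasicircle with any finite number of critical points. We also prove self-similarity when the rotation number and the critical angles lie in one real quadratic field.
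\end{abstract}

\section{Introduction}

Let $f:\RS\to\RS$ be a rational map of degree at least two. Its iterates form a normal family on an open set, the {\em Fatou set}, whose complement is the {\em Julia set} $J(f)$. A periodic component of the Fatou set on which the return map is conjugate to an irrational rotation is a {\em rotation domain}. It is a {\em Siegel disk} or a {\em Herman ring}, according to whether it is a disk or an annulus. When the rotation number is of bounded type, each boundary component is a quasicircle through a critical point of the return map. For disks this is a theorem of Zhang \cite{zhang}, and Shishikura's surgery \cite{shi} carries it over to rings.

Manton and Nauenberg \cite{mn} and Widom \cite{widom} observed numerically that the small scale geometry of such a curve is {\em universal}: it does not depend on the formula for the map. McMullen \cite{mcm} proved universality and self-similarity for quadratic-like maps. Fagella and Henriksen \cite{fh} used surgery to transfer his results to the Herman rings of a family of degree three, at the critical points and their preimages. Avila and Lyubich \cite{al} proved quasiconformal rigidity for Siegel maps with one quadratic critical point. Lim \cite{lim} proved $C^{1+\alpha}$ rigidity for holomorphic maps on an invariant quasicircle with {\em one} critical point, extending the theorem of de Faria and de Melo \cite{dfdm} on critical circle maps.

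In general the boundary carries several critical points, and their relative angles are continuous invariants of the dynamics. This happens already for cubic polynomials \cite{zak}. For several critical points, rigidity was proved by Gorbovickis and Yampolsky \cite{gy} for analytic maps of the {\em round} circle, a setting which excludes the boundaries of rotation domains. Recently Dudko, Lim and Lyubich \cite{dll} proved rigidity of the renormalization attractor of neutral quadratic polynomials. Dudko, Luo and Zhang \cite{dlz} obtained multicritical a priori bounds for polynomials, and they discuss multicritical rigidity as a further problem.

In this paper we prove universality for all rotation domains of bounded type of all rational maps. The underlying result, Theorem A, is local. It allows any finite number of critical points, in any position and of any inner and outer criticality, and it treats rotation domains, Herman quasicircles and analytic circle maps at once.

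The proof uses no Blaschke model and no reflection symmetry. It rests on one estimate for the expansion of the hyperbolic metric on the two sides of the curve (Proposition \ref{expansion}). This estimate shows that certain pullbacks shrink, which lets us build a quasiconformal conjugacy. It also shows that the dynamics is nonlinear at all relevant scales near the curve, which forces the conjugacy to be differentiable.

The plan, a pullback argument in the manner of Sullivan followed by McMullen's inflexibility \cite[Chapter 9]{mcm2}, is the one used in \cite{dfdm,gy,lim}. Expansion near a rotating quasicircle was exploited in \cite{mcm,lim}, and Schwarz lemmas with summable errors in \cite{dfdm}. Shrinking of pullbacks near Siegel disks was proved in \cite{wyzz}, under assumptions on the postcritical set.

\subsection{Setup and statement of results}

An irrational number $\theta$ is of {\em bounded type} if the coefficients of its continued fraction are bounded. We write $p_k/q_k$ for its convergents. All rotation numbers in this paper are of bounded type.

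\begin{definition}[Rotation quasicircle]
Let $\phi:\R/\Z\to\C$ be a quasisymmetric embedding with image $X$, and let $f$ be holomorphic near $X$. We call $X$ a {\em rotation quasicircle} of $f$, with rotation number $\theta$, if
\[ f(\phi(t))=\phi(t+\theta). \]
We call $t$ the {\em angle} of $\phi(t)$. The {\em sides} $\Omega^+$ and $\Omega^-$ are the components of $\RS\setminus X$ on the left and on the right of $X$.
\end{definition}

By a theorem of Petersen \cite{pet}, such a $\phi$ exists whenever a holomorphic map restricts to a homeomorphism of a quasicircle with rotation number of bounded type.

Suppose $f$ has local degree $d$ at $\phi(t)$. Near this point $f^{-1}(X)$ is a star with $2d$ {\em arms}, two of which lie in $X$. The {\em sectors} between the arms are mapped alternately to the two sides, and a sector adjacent to $X$ is mapped to its own side. Hence $\Omega^\pm$ contains an odd number $2d^\pm(t)-1$ of sectors, and $d=d^++d^--1$. The pair $(d^+(t),d^-(t))$ is the {\em type} of $f$ at $t$. The function $t\mapsto(d^+(t),d^-(t))$ is the {\em signature}. It equals $(1,1)$ except at the finitely many critical angles.

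\begin{theoremA}
Let $X$ and $Y$ be rotation quasicircles of $f$ and $g$, with parametrizations $\phi_f$ and $\phi_g$. Suppose that they have the same rotation number, of bounded type, and the same signature. Then $h=\phi_g\circ\phi_f^{-1}$ extends to a quasiconformal map $H:\RS\to\RS$ with the following properties.
\begin{enumerate}[\rm (a)]
\item $H\circ f=g\circ H$ near $X$. If $d^\sigma\equiv1$ for a sign $\sigma$, then $H$ is conformal in $\Omega^\sigma$ near $X$.
\item $H$ is uniformly $C^{1+\alpha}$-conformal on $X$. That is, there are $\alpha,C,r>0$ such that each $x\in X$ has a number $H'(x)\neq0$ with
\[ |H(z)-H(x)-H'(x)(z-x)|\le C|z-x|^{1+\alpha}\quad\text{for }|z-x|<r. \]
\end{enumerate}
\end{theoremA}

Equality of signatures is necessary even for $h$ to extend to an orientation preserving topological conjugacy near $X$.

Now let $U$ be a rotation domain of bounded type of a rational map $f$, and let $X$ be a component of $\partial U$. We pass to the return map, so that $f(U)=U$, and choose coordinates with $X\subset\C$. Since $X$ is a quasicircle, the boundary values of a linearizing map make it a rotation quasicircle, which we orient with $U$ on its left. Then $d^+\equiv1$, and the signature is just the local degree of $f$ as a function of the angle.

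Following \cite{fh}, two closed sets $A$ and $B$ are {\em tightly similar} at $0$ if, for some $\beta>0$, we have $\dist(a,B)=O(|a|^{1+\beta})$ as $a\to0$ in $A$, and likewise with $A$ and $B$ exchanged.

\begin{theoremB}
Let $f$ and $g$ be rational maps of any degrees. Let $X$ and $Y$ be boundary components of rotation domains $U$ of $f$ and $U'$ of $g$, with the same rotation number of bounded type. Let $h:X\to Y$ be an orientation preserving conjugacy.
\begin{enumerate}[\rm (a)]
\item The map $h$ has an extension which is uniformly $C^{1+\alpha}$-conformal on $X$, with nonzero derivative, if and only if it preserves the local degrees of $f$ and $g$.
\item In that case $X$ and $Y$ have the same Hausdorff dimension, and for every $x\in X$ the sets $h'(x)(J(f)-x)$ and $J(g)-h(x)$ are tightly similar at $0$.
\item There are $C,\beta>0$ such that for all $x\in X$ and all small $r$,
\[ \Ar\Big(B(x,r)\setminus\bigcup_{n\ge0}f^{-n}(U)\Big)\le Cr^{2+\beta}. \]
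\end{enumerate}
\end{theoremB}

Near a given point the geometry depends on even less. Define the type of a finite orbit segment $t,t+\theta,\dots,t+(n-1)\theta$ to be the type of $f^n$ at $t$. The type of an infinite segment is that of any finite subsegment containing all its critical angles. This applies to the full orbit $\{t+j\theta\}_{j\in\Z}$, to the forward orbit ($j\ge0$) and to the backward orbit ($j<0$).

\begin{theoremC}
Let $X$ and $Y$ be rotation quasicircles of $f$ and $g$, with rotation numbers of bounded type $\theta$ and $\tilde\theta=(a\theta+b)/(c\theta+d)$. Here $a,b,c,d\in\Z$, $ad-bc=1$ and $\eps:=1/(c\theta+d)>0$. Suppose that, for every $t\in\R$, the full orbits of $t$ under $f$ and of $\eps t$ under $g$ have the same type. Suppose the same for the two forward orbits of $0$, and for the two backward orbits of $0$. Then the map
\[ \phi_f(t)\mapsto\phi_g(\eps t),\qquad |t|\text{ small}, \]
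has a local quasiconformal extension which is $C^{1+\alpha}$-conformal at $\phi_f(0)$, with nonzero derivative.
\end{theoremC}

\begin{corollary}[Self-similarity]\label{selfsim}
Let $X$ be a rotation quasicircle whose rotation number $\theta$ is a quadratic irrational, and let $x\in X$. Suppose that all critical angles, measured from $x$, belong to $\Q(\theta)$. Then $X-x$ is tightly similar at $0$ to $\kappa(X-x)$, for a number $0<|\kappa|<1$ which depends only on $\theta$ and the signature measured from $x$.
\end{corollary}

\begin{remark}
The proof of Theorem B applies equally to transcendental maps when the boundaries are quasicircles in $\C$, as in \cite{zak2,yzz}. The arithmetic hypothesis in Theorem A cannot simply be dropped, since $C^{1+\alpha}$ rigidity fails for some analytic critical circle maps \cite{avila}. Our exponent $\alpha$ is allowed to depend on $f$ and $g$.
\end{remark}

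\section{Preliminaries about rotation quasicircles}\label{prelim}

Fix a rotation quasicircle $X$ of $f$. From now on $c$ and $C$ denote positive constants which depend only on the maps under consideration and may change from line to line. Bounded type is used in the following form: $q_{k+1}\le Cq_k$, and any $n$ consecutive points of an orbit of the rotation are $c/n$-separated and $C/n$-dense in $\R/\Z$.

We call the side $\Omega^\sigma$ {\em tame} if $d^\sigma\equiv1$, and {\em wild} otherwise. A Riemann map of a tame side turns $f|_X$ into an analytic circle diffeomorphism, by Schwarz reflection. Analytic circle diffeomorphisms of bounded type are analytically linearizable \cite{her}. So $\phi$ extends conformally to a strip on that side, still satisfying $f(\phi(\zeta))=\phi(\zeta+\theta)$. The image of the strip is an invariant {\em collar}. If both sides are tame, this proves Theorem A. We therefore assume that at least one side is wild.

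Using Riemann maps and the Beurling--Ahlfors extension \cite{ahl}, extend $\phi$ to a quasiconformal homeomorphism
\[ \phi:\C/\Z\to\RS\setminus\{p^+,p^-\},\qquad p^\pm\in\Omega^\pm. \]
We keep the conformal extension near $\R/\Z$ on a tame side. Let $\rho$ be the hyperbolic metric of $\RS\setminus X$, with balls $B_\rho(z,R)$. The extension can be chosen so that $\phi^*\rho\asymp|d\zeta|/|\im\zeta|$ near $\R/\Z$. The {\em height} of a point is $y(z)=|\im\phi^{-1}(z)|$, and the {\em model diameter} of a set is the diameter of its image under $\phi^{-1}$. For real $t$ and small $s$ put
\[ D(t,s)=\phi(B(t,s)),\qquad T(t,s)=\phi((t-s,t+s)). \]
By quasisymmetry, $D(t,s)$ lies between two round disks about $\phi(t)$ whose radii are comparable to $\diam T(t,s)$.

We only use $f$ on a neighborhood of $X$ in which all its critical points lie on $X$. Suppose $z$ is close to $X$ and $Q\ni f(z)$ is a simply connected domain of small diameter. Then the component of $f^{-1}(Q)$ containing $z$, the {\em pullback} of $Q$, is small and simply connected, and it is mapped properly onto $Q$. If $Q$ misses $X$, then so does the pullback, and $f$ is univalent on it.

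Write $\omega(z,T)$ for the harmonic measure of an arc $T\subset X$ in the side containing $z$, and put $\omega(T)=\omega(p^+,T)+\omega(p^-,T)$.

\begin{lemma}\label{along}
There are constants $c_0<1<C_0$ such that the following holds for $n\ge1$, $0<s\le c_0/n$, $0\le j\le n$ and all $t$.
\begin{enumerate}[\rm (a)]
\item The iterate $f^j$ is defined on $D(t,s)$ and maps it into $D(t+j\theta,C_0s)$.
\item The pullback of $D(t+j\theta,s)$ along the orbit of $\phi(t)$ lies in $D(t,C_0s)$. It is mapped properly by $f^j$, with degree at most $C_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\em One iterate.} For $x\in X$ let $M(x,r)=\max_{|w-x|\le r}|f(w)-f(x)|$. Local degrees are bounded on $X$. Hence, as $r\to0$ with $x$ arbitrary, the maps $\zeta\mapsto(f(x+r\zeta)-f(x))/M(x,r)$ subconverge to nonconstant polynomials. It follows that a continuum through $x$ of diameter $r$ has an image of diameter comparable to $M(x,r)$. It also follows that for each $A$ there is $A'$ such that, for small $r$, we have $M(x,Ar)\le A'M(x,r)$ and the pullback of $B(f(x),AM(x,r))$ lies in $B(x,A'r)$. Taking the continuum to be $\overline{T(t,s)}$ gives both inclusions for $j=1$ and all small $s$.

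\step{A stretch without critical points.} Let $T_i=T(t+i\theta,\ell)$ with $\ell=c_1/n$, where $c_1$ is so small that $T_0,\dots,T_n$ are disjoint. The numbers $\omega_i=\omega(T_i)$ then have sum at most $2$. Consider the Jordan domain
\[ P_i=T_i\cup\{z\notin X:\omega(z,T_i)>A\omega_i\}. \]
The Poisson kernel shows that $P_i$ has small diameter if $A$ is large and $c_1$ is small. Fix such an $A$, and decrease $c_1$ so that $A\omega_i\le1/2$.

Suppose $T_{i-1}$ contains no critical point. The pullback of $P_i$ containing $T_{i-1}$ meets $X$ only in $T_{i-1}$, so it is univalent. The inverse branch preserves sides, and the maximum principle on each half of $P_i$ gives
\[ 1-\omega(f^{-1}(z),T_{i-1})\le\frac{1-\omega(z,T_i)}{1-A\omega_i}. \]
Moreover $\prod(1-A\omega_i)^{-1}\le e^{4A}$. So if $T_i,\dots,T_{k-1}$ contain no critical point, the branch of $f^{-(k-i)}$ is univalent on $T_k\cup\{1-\omega(\cdot,T_k)<e^{-4A}/2\}$. This set contains $D(t+k\theta,c\ell)$, since $\phi$ is quasiconformal. The branch maps $T(t+k\theta,s)$ onto $T(t+i\theta,s)$. Koebe's distortion theorem now gives both inclusions for $f^{k-i}$ when $s\le c\ell$, with a smaller $c$.

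\step{Conclusion.} Each critical point lies in at most one $T_i$. So $f^j$ is a composition of boundedly many maps of the two kinds above, and the inclusions follow if $c_0$ is small. The successive pullbacks in (b) meet $X$ inside the disjoint arcs $T_i$. Each critical point is therefore met at most once, which bounds the degree.
\end{proof}

\section{Expansion near the curve}

We write $z_j=f^j(z)$, and we measure derivatives $\|Df^j(z)\|$ in the metric $\rho$.

\begin{lemma}\label{block}
There are $y_0>0$ and $\lambda>1$ with the following property. Let $z$ lie in a wild side, with $y=y(z)\le y_0$, and let $n=n(z)=\lfloor c_0/2y\rfloor$. If $j\le n$ and $z_j\notin X$, then
\[ y(z_j)\le2C_0y\qquad\text{and}\qquad\|Df^j(z)\|\ge1/2. \]
If $z_n\notin X$, then $\|Df^n(z)\|\ge\lambda$.
\end{lemma}

\begin{proof}
Write $z=\phi(t\pm iy)\in\Omega^\sigma$. By Lemma \ref{along}, $z_j\in D(t+j\theta,2C_0y)$, which is the first inequality.

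\step{Claim 1.} Given $R$, if $y$ is small enough, the inverse branch of $f^j$ taking $z_j$ to $z$ is defined on $B_\rho(z_j,R)$, takes values in $\Omega^\sigma$, and is $2$-Lipschitz.

\smallskip
Use Riemann coordinates on the sides, with $p^\pm$ at the origin. For $i\le j$ let $\tau_i$ be the distance from $z_i$ to the unit circle. By quasisymmetry, $\tau_i\le C\omega(T(t+i\theta,y))$. These arcs are disjoint. So $\sum\tau_i\le C$, and $\sum\tau_i^2\to0$ uniformly as $y\to0$.

Let $Q_i\ni z_i$ be the hyperbolic half-plane whose base arc has a fixed small length and is centered at the radial projection of $z_i$. It has a univalent pullback which contains $z_{i-1}$ and misses $X$. By the Schwarz lemma, this branch of $f^{-1}$ has derivative at most $\rho_{Q_i}/\rho$. For the first quadrant inside the upper half-plane, the ratio of the two metrics is $1/\cos(\arg\zeta)$. Hence $\rho_{Q_i}/\rho\le1+C(R)\tau_i^2$ on $B_\rho(z_i,2R)$. For small $y$ the product of these bounds is at most $2$. The claim follows by pulling back one step at a time.

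\step{Claim 2.} There are an angle $t'$ with $|t'-t|\le C/n$ and a point $w\in\Omega^\sigma\cap D(t',c_0/2n)$ such that $y(w)\asymp1/n$ and $f^n(w)\in X$.

\smallskip
Since $\Omega^\sigma$ is wild, we can choose $t'$ within $C/n$ of $t$ so that $d^\sigma(t'+j\theta)>1$ for some $0\le j<n$. Then $\Omega^\sigma$ contains a sector of $f^n$ at $\phi(t')$ which is mapped to $\Omega^+$, and another which is mapped to $\Omega^-$. Put $s=c_0/(2C_0n)$. By Lemma \ref{along}(b), the two arcs $\phi(t'+n\theta\pm i(0,s/2])$ have lifts which start in these sectors and stay in $D(t',C_0s)$. The lifts miss $X$, so their endpoints $w^\pm$ lie in $\Omega^\sigma$. By Lemma \ref{along}(a),
\[ s/2=y(f^n(w^\pm))\le2C_0\,y(w^\pm). \]
So the segment joining $w^+$ to $w^-$ in the coordinate $\phi^{-1}$ has height comparable to $1/n$ throughout. Its image under $f^n$ joins the two sides, and hence meets $X$. This proves the claim.

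\medskip
The point $w$ is at bounded $\rho$-distance from $z$. Suppose $z_n\notin X$. Then $w\ne z$, and at $z$ the metric $\rho$ is at most $k$ times the hyperbolic metric of $\Omega^\sigma\setminus\{w\}$, for a constant $k<1$. The branch of Claim 1, with $j=n$, omits $w$. By the Schwarz lemma its derivative at $z_n$ is at most $k\coth(R/2)$. We fix $R$ so large that this is less than $1$, and then choose $y_0$.
\end{proof}

An orbit is {\em wild} if all its points lie in wild sides and have height at most $y_0$. It may change sides any number of times.

\begin{proposition}\label{expansion}
There is $\beta>0$ such that every wild orbit $z_0,\dots,z_n$ satisfies
\[ \|Df^n(z_0)\|\ge c\,\max\Big\{1,\ n\,y(z_n),\ \frac{y(z_n)}{y(z_0)}\Big\}^{\beta}. \]
Along an infinite wild orbit, $\|Df^n(z_0)\|\to\infty$.
\end{proposition}

\begin{proof}
Put $t_0=0$ and $t_{i+1}=t_i+n(z_{t_i})$, and let $t_k\le n<t_{k+1}$. Lemma \ref{block} gives $\|Df^n(z_0)\|\ge\lambda^k/2$. It also gives $y(z_n)\le(2C_0)^{k+1}y(z_{t_i})$ for $0\le i\le k$. Therefore
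\[ n\,y(z_n)\le\sum_{i=0}^k\frac{y(z_n)}{y(z_{t_i})}\le(k+1)(2C_0)^{k+1}. \]
So the maximum in the statement is at most $C^{k+1}$, which proves the estimate. Along an infinite orbit, $k\to\infty$.
\end{proof}

\begin{corollary}\label{space}
For each $R$ there is $y_R>0$ such that, along a wild orbit of heights at most $y_R$, the inverse branch of $f^n$ is defined on $B_\rho(z_n,R)$. It is $C$-Lipschitz for $\rho$, with $C$ independent of $R$.
\end{corollary}

\begin{proof}
Suppose this holds for the branch from $z_n$ back to $z_j$. Its image lies in $B_\rho(z_j,CR)$, which has small Euclidean diameter if $y_R$ is small. So it can be pulled back once more, to a small set in the side of $z_{j-1}$. All orbits involved are wild, and Proposition \ref{expansion} gives the Lipschitz bound again.
\end{proof}

\section{Quasiconformal pullback and Proof of Theorem A(a)}

We shall use two standard facts. The {\em extension theorem} \cite[Theorem II.8.1]{lv} says that a quasiconformal embedding of a domain agrees, on any given compact subset, with a quasiconformal homeomorphism of $\RS$. {\em Rickman's lemma} (see \cite{bf}) says that a homeomorphism which agrees with a $K$-quasiconformal homeomorphism of $\RS$ on a closed set, and is $K$-quasiconformal off that set, is $K$-quasiconformal.

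\subsection{Lifts}

To keep track of inverse branches, we first extend the germs $f$ and $g$ to topological branched coverings of the sphere.

At each point $\phi_f(t)$ attach $d^\sigma(t)-1$ closed Jordan disks inside $\Omega^\sigma$. Choose them to avoid $p^\sigma$, and to meet $X$ and one another only at their points of attachment. Define $F_0=f$ on $X$, and let $F_0$ map each of these disks homeomorphically onto $\overline{\Omega^{-\sigma}}$. The rest of $\Omega^\sigma$ is a disk whose ideal boundary now covers $X$. Extend $F_0$ over it by coning, with $F_0(p^\sigma)=p^\sigma$. The branched covering $F_0$ has the signature of $f$. Matching sectors, we get $f=F_0\circ\eta$ near $X$, for a homeomorphism $\eta$ which is the identity on $X$. By the Schoenflies theorem we may extend $\eta$ from a neighborhood of $X$ to the sphere, fixing $p^\pm$.

The map $F=F_0\circ\eta$ equals $f$ near $X$. The set $P=X\cup\{p^\pm\}$ is forward invariant under $F$ and contains its critical values.

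Let $H_*=\phi_g\circ\phi_f^{-1}$, a quasiconformal homeomorphism of the sphere. Since the signatures agree, there is a homeomorphism $H_*'$ near $X$ which extends $h$ and satisfies $g\circ H_*'=H_*\circ f$. Extend it to the sphere with $H_*'(p^\pm)=H_*(p^\pm)$. Then $G=H_*\circ F\circ(H_*')^{-1}$ equals $g$ near $Y$.

Let $\mathcal H$ be the set of homeomorphisms of $\RS$ which agree with $H_*$ on $P$. By Alexander's trick they are all isotopic relative to $P$. Lifting isotopies, we see that each $H\in\mathcal H$ has a unique lift $\Lift H\in\mathcal H$, with
\[ G\circ\Lift H=H\circ F. \]
The lifts have two properties.
\begin{enumerate}[(L1)]
\item If $H$ and $\tilde H$ are isotopic relative to a closed set $S\supset P$, then $\Lift^nH$ and $\Lift^n\tilde H$ are isotopic relative to $F^{-n}(S)$. In particular, all the maps $\Lift^nH$ with $H\in\mathcal H$ and $n\ge m$ agree on $F^{-m}(X)$.
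\item If $H=H_*$ on a thin invariant collar in a tame side, then $\Lift H=H_*$ on that collar. This holds because $H_*$ is a conjugacy there.
\end{enumerate}

\subsection{Lakes}

Let $V=\phi((-\ell,\ell)+i(-\ell,\ell))$ and $V^\sigma=V\cap\Omega^\sigma$. A {\em lake} of generation $n$ over $V$ is a component of $F^{-n}(V^\sigma)$ whose closure meets $X$, where $\Omega^\sigma$ is wild. The word is borrowed from \cite{dl}. A lake is mapped homeomorphically onto $V^\sigma$, and its intermediate images are lakes. The next lemma takes the place of complex bounds.

\begin{lemma}\label{lakes}
If $\ell$ is small, every lake of generation $n\ge1$ has model diameter at most $C_1\min\{\ell,1/n\}$. In particular, $F=f$ near its closure.
\end{lemma}

\begin{proof}
Let $\Lambda$ be a lake, let $\psi:V^\sigma\to\Lambda$ be the inverse of $F^n$, and let $\phi(t)\in\overline\Lambda\cap X$. Put $s=c_0/3n$. Since $V\subset D(t+n\theta,3\ell)$, Lemma \ref{along}(b) settles the case $s\ge\ell$.

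Let $s<\ell$, and assume the lemma for all earlier generations. Then $\Lambda$ is a pullback of a set of model diameter at most $C_1\ell$. If $\ell$ is small in terms of $C_1$, all orbits from $\Lambda$ to $V^\sigma$ are therefore $f$-orbits of height as small as we wish. They are wild, because a tame collar is invariant. It suffices to prove $\Lambda\subset D(t,C/n)$ with $C$ independent of $C_1$ and $\ell$.

\step{The upper part.} Let $V'=\{z\in V^\sigma:y(z)\ge s/2\}$. By Proposition \ref{expansion}, $\|D\psi(z)\|\le C(n\,y(z))^{-\beta}$. Join two points of $V'$ by two vertical segments and a horizontal one at height $\ell/2$, in the coordinate $\phi^{-1}$. The image of this path has $\rho$-length at most
\[ C+C\int_{s/2}^{\ell}(ny)^{-\beta}\,\frac{dy}{y}\le C. \]
The connected set $V^\sigma\cap D(t+n\theta,s)$ meets $V'$, and its image under $\psi$ accumulates at $\phi(t)$. By Lemma \ref{along}(b) that image lies in $D(t,C_0s)$. Hence $\psi(V')\subset D(t,C/n)$.

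\step{The lower part.} Any other point $\phi(u\pm iy)$ of $V^\sigma$ is joined to $V'$ by a vertical segment $I\subset\overline{D(u,s/2)}$. For $0\le k\le n$ let $I_k=f^{n-k}(\psi(I))$, and let $D_k$ be the component of $F^{-k}(D(u,s))$ containing $I_k$. As long as $D_k$ meets $X$, it is the pullback described in Lemma \ref{along}(b). If this persists up to $k=n$, then $\psi(I)$ has model diameter at most $C/n$.

Otherwise let $k$ be the first index for which $D_k$ misses $X$. The last pullback is then univalent, so $f^k:D_k\to D(u,s)$ is a proper map between disks, of degree at most $C_0$. The segment $I$ has bounded hyperbolic diameter in $D(u,s)$. Since the degree is bounded, the connected set $I_k$ has bounded hyperbolic diameter in $D_k$, and hence bounded $\rho$-diameter. By Corollary \ref{space}, so does $\psi(I)$.

In both cases $\psi(I)$ meets $\psi(V')$, and so lies in $D(t,C/n)$.
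\end{proof}

\subsection{Construction of the conjugacy}

We first conjugate a map made of two iterates on each wild side, in the spirit of de Faria's holomorphic pairs \cite{df}. The point at which the iterate changes is chosen separately on each side. This is why no point needs to be critical for both sides.

\step{Step 1. Choices.} Take $\ell$ so small that Lemma \ref{lakes} applies to $f$ with $\ell$ and to $g$ with $2\ell$. Let $T=T(0,\ell)$, and let $T_0$ be its open middle third.

Let $\Omega^\sigma$ be wild. The points of $X$ from which an arm of some $f^{-m}(X)$ enters $\Omega^\sigma$ are dense, and such an arm persists when $m$ increases. So we can fix one $m$ and, for each wild side, three such points $a_1^\sigma$, $b^\sigma$, $a_2^\sigma$ in the open left, middle and right thirds of $T$. Choose one arm in $\Omega^\sigma$ at each of them.

The map $\Lift^mH_*$ is quasiconformal near $X$. By the extension theorem there is a quasiconformal $H_0\in\mathcal H$ which agrees with it near $X$. Put $H_n=\Lift^nH_0$. Decrease the height of the box $V$ until $H_0(V)$ lies in the box of size $2\ell$ for $g$, and let $W$ be the union of the wild halves $V^\sigma$. From now on lakes are taken over this $V$ for $f$, and over $H_0(V)$ for $g$. They lie in lakes of Lemma \ref{lakes}, and $H_n$ maps lakes of generation $n$ to lakes.

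For each wild side choose closed Jordan disks $R_1^\sigma,R_2^\sigma\subset V^\sigma\cup T$ with disjoint interiors, meeting $X$ in $[a_1^\sigma,b^\sigma]$ and $[b^\sigma,a_2^\sigma]$. We require that, near $X$, their boundaries consist of these arcs and the chosen arms. Let $R$ be any of these disks. If $N$ is a thin enough neighborhood of $X$, then $\partial R\cap N\subset F^{-m}(X)$. By (L1),
\begin{equation}\label{agree}
H_n=H_0\quad\text{on }\partial R\cap N,\qquad n\ge m.
\end{equation}
Also $H_n$ is quasiconformal near $\partial R\cap N$. Indeed, the orbits of these points and of their $H_0$-images stay close to $X$ and $Y$ for $m$ steps, and then lie on these curves.

Let $n$ be large and let $\Lambda$ be a lake of generation $n$. By Lemma \ref{lakes}, $\overline\Lambda\subset N$ and $H_n(\overline\Lambda)\subset H_0(N)$. Since $\Lambda$ misses $F^{-m}(X)$, it misses $\partial R$. By \eqref{agree}, $H_n(\Lambda)$ misses $\partial H_0(R)$. The sets $H_n(R)$ and $H_0(R)$ coincide near each point of $Y$, by \eqref{agree} and because both maps preserve orientation. Consequently
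\begin{equation}\label{inside}
\text{either }\Lambda\cap R=\emptyset,\quad\text{or }\Lambda\subset R\text{ and }H_n(\Lambda)\subset H_0(R).
\end{equation}

Let $\{n_1,n_2\}=\{q_k,q_{k+1}\}$ with $k$ large, numbered so that $n_i\theta\equiv u_i\pmod 1$ with $u_2<0<u_1$ small. We {\em select} the lakes of generation $n_i$ which lie in $R_i^\sigma$, for $i=1,2$ and each wild side. The selected lakes are finite in number and pairwise disjoint. Let $E$ be the union of $X$ and their closures, a compact connected set.

\step{Step 2. The initial map.} Let $O$ be a small neighborhood of $E$. Define a map to be $H_{n_i}$ on $O\cap R_i^\sigma$, and $H_0$ outside the union of the disks $R_i^\sigma$. Its domain is open, and it is continuous by \eqref{agree}. If $O$ is small, \eqref{agree} and \eqref{inside} show that it sends $O\cap\operatorname{int}R_i^\sigma$ into $H_0(\operatorname{int}R_i^\sigma)$. So it is injective. It is quasiconformal, since each piece is and the pieces meet along finitely many quasiarcs.

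Apply the extension theorem to the union of $\RS\setminus W$ and a compact connected neighborhood of $E$. We obtain a $K$-quasiconformal map $H^{(1)}\in\mathcal H$, for some $K$, such that
\[ H^{(1)}=H_0\ \text{ off }W,\qquad H^{(1)}=H_{n_i}\ \text{ in }R_i^\sigma\text{ near }E. \]

\step{Step 3. Iteration.} Define $H^{(k+1)}$ to be $\Lift^{n_i}H^{(k)}$ on the selected lakes of generation $n_i$, and $H^{(1)}$ elsewhere. Suppose that $H^{(k)}$ is $K$-quasiconformal and equals $H_0$ off $W$. By Alexander's trick it is isotopic to $H_0$ relative to $\RS\setminus W$. By (L1), on each selected lake $\Lift^{n_i}H^{(k)}$ has the same image and boundary values as $H^{(1)}$. So $H^{(k+1)}$ is a homeomorphism, equal to $H_0$ off $W$. On a selected lake it is $H^{(k)}$ composed with conformal maps. By Rickman's lemma it is $K$-quasiconformal.

Consider the map equal to $f^{n_i}$ on the selected lakes of generation $n_i$. If the orbit of $z$ under this map leaves the selected lakes, then $H^{(k)}(z)$ is eventually constant. Such points are dense. Otherwise some disk would have an infinite wild orbit, and the Schwarz lemma would bound $\|Df^n\|$ at its center, contrary to Proposition \ref{expansion}. By compactness, $H^{(k)}$ converges to a $K$-quasiconformal map $\hat H\in\mathcal H$, equal to $H_0$ off $W$. It satisfies
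\begin{equation}\label{fixed}
\Lift^{n_i}\hat H=\hat H\quad\text{in }R_i^\sigma\text{ near }X.
\end{equation}
On the selected lakes this follows by passing to the limit. Every other point of $R_i^\sigma$ close enough to $X$ lies outside $F^{-n_i}(W)$, and there both maps equal $H_{n_i}$.

\step{Step 4. From the two iterates to $f$.} We claim that
\begin{equation}\label{returns}
x\in T_0,\ f^n(x)\in T_0\quad\Longrightarrow\quad\Lift^n\hat H=\hat H\ \text{ near }x.
\end{equation}
Choose $j_0\ge n$ so that $f^j(x)$ is not critical for $f^m$ when $j\ge j_0$. Fix one of the finitely many sectors $S$ of $f^{j_0}$ at $x$, regarded as a germ at $x$. Each germ $f^j(S)$ lies in one side $\Omega^{\sigma_j}$, and $\sigma_j$ is constant for $j\ge j_0$. Write $j\sim k$ if $\Lift^j\hat H=\Lift^k\hat H$ on $S$. By continuity it suffices to show $0\sim n$.

Suppose that $f^j(x)\in T_0$ and $\Omega^{\sigma_j}$ is wild. The germ $f^j(S)$ misses the chosen arms, so it lies in one disk $R_i^{\sigma_j}$. The maps $\Lift^j\hat H$ and $\Lift^{j+n_i}\hat H$ send $S$ into the same sector of $g^j$, by (L1). By \eqref{fixed} their compositions with $g^j$ agree on $S$. Hence $j\sim j+n_i$. The point $f^{j+n_i}(x)$ is again in $T_0$, since it is obtained by a small step towards $b^{\sigma_j}$, possibly passing it. If instead $\Omega^{\sigma_j}$ is tame, then all later sides are tame, and (L2) shows in the same way that all times from $j$ on are equivalent.

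Starting from $0$ and from $n$ we thus get two increasing chains of equivalent times. If the eventual side is tame, both chains reach a tame time, and $0\sim n$. If the eventual side $\Omega^\sigma$ is wild, let $b$ be the angle of $b^\sigma$. After time $j_0$ both chains follow the map which adds $u_1$ to angles left of $b$ and $u_2$ to angles right of $b$. Every orbit of this map enters $[b+u_2,b+u_1)$, where it is the first return map of the rotation. So both chains contain all late visits of $x$ to this arc. This proves \eqref{returns}.

For $x\in X$ choose $k\ge0$ with $f^k(x)\in T_0$, and let $H=\Lift^k\hat H$ near $x$. By \eqref{returns} this germ does not depend on $k$. We get a locally quasiconformal map near $X$ which extends $h$, and so is injective near $X$. The identity $g\circ\Lift^{k+1}\hat H=\Lift^k\hat H\circ f$ shows that $H$ is a conjugacy. By (L2) it equals the conformal map $H_*$ on a tame collar. The extension theorem completes the proof of Theorem A(a). \qed

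\section{Regularity of the conjugacy.\\ Proof of Theorem A(b)}

We first show that disks near $X$ can be carried to the curve or into a tame collar, even when they are much smaller than their distance to $X$.

\begin{proposition}\label{zoom}
Let $N$ be a neighborhood of $X$. There are $\delta,s_0,C>0$ with the following property. If $s\le s_0$ and $\dist(z,X)\le s^{1-\delta}$, then there are $w\in B(z,Cs)$ and $n\ge0$ such that $f^n$ is univalent on $B(w,s/C)$, the orbit of this disk up to time $n$ lies in $N$, and either
\begin{enumerate}[\rm (i)]
\item $f^n(w)\in X$, or
\item $w=z$ and $f^n(B(z,s/C))$ lies in a tame collar.
\end{enumerate}
\end{proposition}

\begin{proof}
{\em Claim.} If $z$ lies in a wild side and $s=\dist(z,X)$ is small, then (i) holds with a disk which lies within bounded $\rho$-distance of $z$.

\smallskip
Take $n$, $t'$ and $w$ from Claim 2 in Lemma \ref{block}. Rescale $f^n$ on $D(t',c_0/n)$ by affine maps, so that the arc $T(t',c_0/2n)$ and its image have unit size. By Lemma \ref{along}(a) and quasisymmetry, these maps and their domains form a precompact family with nonconstant limits. So in a disk $B(w,cs)$ the number of critical points of $f^n$ is bounded. For the same reason, the image of $B(w,cs/2)$ contains a disk of definite rescaled size about $f^n(w)\in X$. That disk contains a point of $X$ at definite distance from the critical values of $f^n|_{B(w,cs)}$. Its preimage in $B(w,cs/2)$ is the center of a disk of univalence with radius comparable to $s$. This proves the claim.

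\medskip
In general put $\xi_j=s\,|(f^j)'(z)|/\dist(z_j,X)$, with $\xi_j=\infty$ if $z_j\in X$. Then $\xi_0\ge s^\delta$, and $\xi_j\asymp\xi_0\|Df^j(z)\|$ while the orbit is near $X$ and off it. Let $n$ be the first time at which $\xi_n\ge1$ or $z_n$ is not in a wild side.

By H\"older continuity, $y(z)\le Cs^{a(1-\delta)}$ for a fixed $a>0$. For $j<n$, as long as the orbit is wild, Proposition \ref{expansion} gives
\[ y(z_j)\le C\,y(z)\,\xi_0^{-1/\beta}\le Cs^{a(1-\delta)-\delta/\beta}. \]
Choose $\delta$ so that the exponent is positive. One step multiplies heights by at most a constant. By induction, all heights up to time $n$ are therefore as small as we wish if $s_0$ is small. Proposition \ref{expansion} also shows that $n$ is finite.

The map $f^n$ is univalent on $B(z,cs)$. This is clear if $n=0$. If $n\ge1$, note that $f$ is univalent on $B(z_{n-1},c\dist(z_{n-1},X))$, because its critical points lie on $X$. By Corollary \ref{space} this disk pulls back univalently to $z$. Since $\xi_{n-1}<1$, Koebe's one-quarter theorem gives the assertion.

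Fix a large constant $A$. If $\xi_n\ge A$, the one-quarter theorem shows that $f^n(B(z,cs/2))$ meets $X$, which gives (i). If $\xi_n<A$ and $z_n$ lies in a tame side, the distortion theorem gives (ii). In the remaining case $z_n$ lies in a wild side and $1\le\xi_n<A$. Apply the claim at $z_n$, and pull the resulting disk back to $z$ using Corollary \ref{space} and the distortion theorem. This gives (i).
\end{proof}

The next definition is a simplified form of McMullen's uniform twisting \cite{mcm2}.

\begin{definition}
Let $\nu$ be a bounded Beltrami differential. A disk $B$ of radius $s$ is {\em $C$-twisted} for $\nu$ if it contains a disk $B(w,r)$ with $r\ge s/C$ such that either $\nu=0$ on $B(w,r)$, or there is a holomorphic map $\chi:B(w,r)\to B$ with
\[ \chi'(w)=0,\qquad\diam\chi(B(w,r/2))\ge s/C,\qquad\chi^*\nu=\nu. \]
We say that $\nu$ is {\em twisted along $X$} if there are $C,\delta,s_0>0$ such that $B(z,s)$ is $C$-twisted whenever $s\le s_0$ and $\dist(z,X)\le s^{1-\delta}$.
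\end{definition}

By normality, the condition on $\chi$ implies $\diam\chi(B(w,ar))\ge c(a,C)s$ for every $a\in(0,1)$. So the disk $B(w,r)$ may be shrunk by a fixed factor, at the cost of a larger $C$.

\begin{lemma}\label{twisted}
The Beltrami coefficient $\mu$ of the conjugacy $H$ is twisted along $X$.
\end{lemma}

\begin{proof}
Near $X$, the coefficient $\mu$ is $f$-invariant, and it vanishes on a tame side. First consider a small disk $B=B(\phi(t),s)$, and let $\ell$ be maximal with $D(t,\ell)\subset B$. Take a denominator $q=q_k$ comparable to a large fixed multiple of $1/\ell$. There is a critical point $\phi(t')$ of $f^q$ with $|t'-t|\le C/q$. By Lemma \ref{along}(a), both $D(t',c_0/q)$ and its image under $f^q$ lie in $B$. For fixed $c$, the image of $T(t',c/q)$ has diameter comparable to $s$. So $\chi=f^q$ shows that $B$ is twisted, with a uniform constant.

For a general disk, apply Proposition \ref{zoom} with a small fixed multiple of $s$, decreasing $\delta$ slightly. In case (ii), $\mu$ vanishes on the disk obtained. In case (i), pull back a twisted disk centered at $f^n(w)$, using Koebe's theorem.
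\end{proof}

The following lemma is a version of McMullen's inflexibility argument. We give a direct proof. Put
\[ \mathcal E(z,s)=\sup\Big\{s^{-2}\Big|\int\nu\psi\,dA\Big|\ :\ \psi=0\text{ off }B(z,s),\ \Lip\psi\le1/s\Big\}. \]

\begin{lemma}\label{inflex}
If $\nu$ is twisted along $X$, then $\mathcal E(x,s)\le C's^\gamma$ for all $x\in X$ and $s\le1$. Here $C',\gamma>0$ depend only on $C,\delta,s_0$ and a bound for $\|\nu\|_\infty$.
\end{lemma}

\begin{proof}
{\em Claim.} There is $M=M(C)\ge2$ with the following property. If all disks $B(z',s')$ with $|z'-z|\le Ms$ and $s/M\le s'\le Ms$ are $C$-twisted, then $\mathcal E(z,s)$ is at most half the supremum of $\mathcal E(z',s')$ over these disks.

\smallskip
Suppose this fails for differentials $\nu_k$ and numbers $M_k\to\infty$. Rescale so that $z=0$ and $s=1$. Multiply $\nu_k$ by a constant so that the supremum is $1$; then $\mathcal E(0,1)>1/2$. Let $\psi$ be Lipschitz and supported in $B(0,R)$, with $R\ge1$. For large $k$, a partition of unity at scale $1/M_k$ gives
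\[ \Big|\int\nu_k\psi\,dA\Big|\le A\Big(\|\psi\|_{L^1}+\frac{R^2\Lip\psi}{M_k}\Big), \]
with an absolute constant $A$. So along a subsequence there is $\nu_\infty\in L^\infty$ such that $\int\nu_k\psi_k\to\int\nu_\infty\psi$ whenever $\psi_k\to\psi$ uniformly, with bounded supports and bounded Lipschitz constants. By the Arzel\`a--Ascoli theorem, $\nu_\infty\neq0$.

Every disk is $C$-twisted for $\nu_\infty$. Vanishing on a subdisk clearly passes to the limit. Otherwise the maps $\chi_k$ subconverge to a nonconstant $\chi$. Where $\chi$ is univalent, invariance reads
\[ \int\nu_k\psi\,dA=\int\nu_k\cdot\big(\psi/(\chi_k')^2\big)\circ\chi_k^{-1}\,dA, \]
and this also passes to the limit.

Now blow up $\nu_\infty$ at a Lebesgue point where it is nonzero. In the same way, the unit disk is twisted for a nonzero constant differential. But invariance of a constant differential makes $\overline{\chi'}/\chi'$ constant. Then $\chi'$ is constant, hence zero, a contradiction. This proves the claim.

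\medskip
Apply the claim $k$ times, starting from $(x,s)$. The disks which occur have centers within $2M^ks$ of $x$ and radii between $M^{-k}s$ and $M^ks$. For small $s$ they are all twisted as long as $2M^{2k}\le s^{-\delta}$. Since always $\mathcal E\le\pi\|\nu\|_\infty$, the largest such $k$ gives $\mathcal E(x,s)\le\pi2^{-k}\|\nu\|_\infty\le C's^\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem A(b)]
After postcomposing with a M\"obius map, we may assume $H(\infty)=\infty$. For $\tau\in[0,1]$ let $\Phi_\tau$ be the quasiconformal map with coefficient $\tau\mu$ which fixes $0$, $1$ and $\infty$. Then $\Phi_0$ is the identity, and $\Phi_1$ equals $H$ up to an affine map. Let $\nu_\tau$ be the derivative at $\tau'=\tau$ of the Beltrami coefficient of $\Phi_{\tau'}\circ\Phi_\tau^{-1}$. These differentials are uniformly bounded.

If $\chi$ preserves $\mu$, then $\Phi_\tau\circ\chi\circ\Phi_\tau^{-1}$ is holomorphic and preserves $\nu_\tau$. If $\mu$ vanishes on a set, then $\nu_\tau$ vanishes on its image. The maps $\Phi_\tau$ are uniformly quasisymmetric, with power bounds on ratios of distances. So Lemma \ref{twisted} shows that $\nu_\tau$ is twisted along $\Phi_\tau(X)$, with constants independent of $\tau$.

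Let $x\in X$, and let $z_1,z_2$ be at distances between $r/2$ and $r$ from $x$. Denote images under $\Phi_\tau$ by a tilde. The variational formula for the Beltrami equation \cite[Chapter V]{ahl} gives
\[ \frac{d}{d\tau}\log\frac{\tilde z_1-\tilde x}{\tilde z_2-\tilde x}=-\frac1\pi\int\nu_\tau k\,dA,\qquad k(w)=\frac{\tilde z_1-\tilde z_2}{(w-\tilde x)(w-\tilde z_1)(w-\tilde z_2)}. \]
Put $s=|\tilde z_1-\tilde x|\asymp|\tilde z_2-\tilde x|$. By H\"older continuity, $s$ is bounded by a fixed positive power of $r$. The residues of $k$ are $O(1/s)$, and $k=O(s/|w-\tilde x|^3)$ far from the poles.

Fix a small $a>0$. Multiply $k$ by cutoff functions so that it vanishes within $s^{1+a}$ of the poles and outside $B(\tilde x,s^{1-a})$. This changes $k$ by $O(s^a)$ in $L^1$, and the new function has Lipschitz constant $O(s^{-3-2a})$. By Lemma \ref{inflex},
\[ \Big|\int\nu_\tau k\,dA\Big|\le Cs^a+C\,\mathcal E(\tilde x,s^{1-a})\,s^{3(1-a)}s^{-3-2a}\le Cs^a+Cs^{\gamma(1-a)-5a}. \]
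Both exponents are positive if $a$ is small. Put $Q(z)=(H(z)-H(x))/(z-x)$. Integrating in $\tau$, we find $\alpha>0$ such that
\[ Q(z_1)/Q(z_2)=1+O(r^\alpha), \]
uniformly in $x$. Multiplying over dyadic scales shows that $Q(z)$ has a limit $H'(x)\neq0$ as $z\to x$. It also shows that $|H'(x)|\asymp1$ and $Q(z)=H'(x)+O(|z-x|^\alpha)$.
\end{proof}

\section{Geometry of the boundary.\\ Proof of Theorems B and C and Corollary \ref{selfsim}}

\subsubsection*{Proof of Theorem B}

Part (a). Choose the origins of the angles so that $h=\phi_g\circ\phi_f^{-1}$. If $h$ preserves local degrees, the signatures agree and Theorem A applies. Conversely, the local degree $d$ at $x$ is determined by the relation $|f(x')-f(x)|\asymp|x'-x|^d$ as $x'\to x$ in $X$. A conjugacy with nonzero derivatives at $x$ and $f(x)$ preserves this relation.

Part (b). The map $h$ is bi-Lipschitz, so it preserves dimension. Let $z\in J(f)$, with $r=|z-x|$ small. Apply Proposition \ref{zoom} with $s=r^{1/(1-\delta)}$, in a neighborhood on which $H$ is a conjugacy. Case (ii) would put $z$ in the Fatou set. So some $w\in B(z,Cs)$ reaches $X$ without leaving that neighborhood. Then $H(w)$ is mapped to $Y$ by an iterate of $g$, and hence lies in $J(g)$. Moreover
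\[ |H(w)-h(x)-h'(x)(z-x)|\le Cr^{1/(1-\delta)}+Cr^{1+\alpha}. \]
This is one half of tight similarity. The other half follows by exchanging $f$ and $g$.

Part (c). In case (ii) of Proposition \ref{zoom}, the disk $B(w,s/C)$ is mapped into $U$. In case (i) a subdisk of comparable size is, by Koebe's theorem and because $X$ is a quasicircle. Hence there are $\delta'>0$ and an integer $b$ with the following property. Whenever a square in $B(x,2r)$ of side at least $r^{1+\delta'}$ is cut into $b^2$ equal squares, one of them lies in a preimage of $U$. Starting from a square which contains $B(x,r)$, we can subdivide at least $c\log(1/r)$ times. Each subdivision removes the fraction $b^{-2}$ of the remaining area. \qed

\subsubsection*{Proof of Theorem C}

We use the classical device of gluing the ends of an arc to turn a return map into a map of a closed curve.

Let $\Gamma=\Z+\theta\Z$, so that $\eps\Gamma=\Z+\tilde\theta\Z$. For $u\in\Gamma$ define integers $n(u)$ and $\tilde n(u)$ by $u\equiv n(u)\theta$ and $\eps u\equiv\tilde n(u)\tilde\theta$ modulo $1$. With $a,b,c,d$ as in the statement we have $a-c\tilde\theta=\eps$, and a direct computation gives
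\begin{equation}\label{times}
n(u)=\eps\,\tilde n(u)+c\,\eps u.
\end{equation}
If $u\ne0$ is small, then $|n(u)|$ is large, so $n(u)$ and $\tilde n(u)$ have the same sign.

Take $u=q_k\theta-p_k>0$ and $v=q_{k+1}\theta-p_{k+1}<0$ with $k$ large. Let $I=[t_0,t_0+u)$ contain $0$ in its interior, where the orbit of $t_0$ contains no critical angle. The first return of the rotation to $I$ is $t\mapsto t+v$ if this lies in $I$, and $t\mapsto t+v+u$ otherwise.

Glue the two ends of a thin neighborhood of $\phi_f(\overline I)$ by $f^{n(u)}$, which is conformal near $\phi_f(t_0)$. The result is an annulus, which we embed conformally in $\C$. The two branches $f^{n(v)}$ and $f^{n(v)+n(u)}$ of the return map differ by the gluing map wherever they meet. So they define one holomorphic map $f_I$ near the image of the arc. That image is a rotation quasicircle of $f_I$, parametrized by $\R/u\Z$, and its rotation number $v/u$ is of bounded type. The type of $f_I$ at $t$ is the type of the {\em excursion} of $t$, that is, of its orbit up to but excluding the next return.

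By \eqref{times}, multiplication by $\eps$ preserves the time order of the visits of an orbit to $I$. So it conjugates the return to $I$ with the return to $\eps I$. The same gluing, with $\tilde n$ in place of $n$, gives a map $g_{\eps I}$ with the same rotation number.

It remains to compare signatures. Only finitely many orbits contain critical angles, and by hypothesis multiplication by $\eps$ matches those of $f$ with those of $g$. Take such an orbit $t_1+\Gamma\neq\Gamma$. Its critical angles, and those of the corresponding orbit of $g$, occur within a bounded time of $t_1$ and $\eps t_1$. If $I$ is small, every visit $t\in I$ has $|n(t-t_1)|$ large. By \eqref{times}, $\tilde n(t-t_1)$ is then large with the same sign. So for both maps all critical angles of the orbit fall in the excursion which starts at the last visit with negative time. These two excursions correspond, and they have the type of the full orbits.

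For the orbit of $0$ the same reasoning applies to all visits $t\neq0$. The excursion starting at $0$ has the type of the forward orbit, and the preceding one has the type of the backward orbit. All other excursions have type $(1,1)$.

Thus $f_I$ and $g_{\eps I}$ have the same signature. The gluing charts are conformal near $\phi_f(0)$ and $\phi_g(0)$, so Theorem A gives the result. \qed

\subsubsection*{Proof of Corollary \ref{selfsim}}

Measure angles from $x$. Since $\theta$ is a quadratic irrational, it is fixed by a matrix in $SL_2(\Z)$ with $\eps=1/(c\theta+d)\in(0,1)$, and then $\eps\Gamma=\Gamma$. The critical angles lie in $\frac1m\Gamma$ for some integer $m$. After passing to a power of the matrix, multiplication by $\eps$ is the identity on the finite group $\frac1m\Gamma/\Gamma$. It is then a permutation of $\R/\Gamma$ which fixes every critical orbit. So Theorem C applies with $g=f$.

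We obtain a map $\Psi$ with $\Psi(\phi(t))=\phi(\eps t)$ for small $t$, and
\[ \Psi(z)=x+\kappa(z-x)+O(|z-x|^{1+\alpha}),\qquad\kappa=\lim_{t\to0}\frac{\phi(\eps t)-x}{\phi(t)-x}\neq0. \]
It sends a neighborhood of $x$ in $X$ onto another such neighborhood, which gives the tight similarity. By quasisymmetry, $|\phi(\eps^jt)-x|\le\frac12|\phi(t)-x|$ for some fixed $j$, so $|\kappa|<1$. The number $\eps$ depends only on $\theta$ and the signature. By Theorem A(b), so does the limit $\kappa$. \qed

\end{document}
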